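\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}

\title[Closed geodesics beyond the contact case]{Index bounds for horizontal loops and closed sub-riemannian geodesics beyond the contact case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lerario and Mondino proved that every compact contact sub-riemannian manifold has a closed geodesic. We prove the same, for every metric, for all distributions of step two, all medium fat distributions and all distributions of rank two and step three. More generally, it is enough that no generalized Legendre form of the distribution be both semidefinite and degenerate.

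We also determine up to which step the underlying min-max principle holds. In step two, every positive min-max level of the energy is attained by a normal closed geodesic. In step three, we construct a real-analytic structure with a positive min-max level that is not the energy of any closed geodesic, normal or abnormal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Closed geodesics and min-max levels}
Let $M$ be a compact connected manifold without boundary, of dimension $n\geq2$. Let $\Delta\subset TM$ be a smooth bracket-generating subbundle of rank $d$, equipped with a smooth scalar product. We write $\Lambda$ for the space of horizontal loops $\R/\Z\to M$ of class $W^{1,2}$, and $J(\gamma)=\frac12\int_0^1|\dot\gamma|^2$ for the energy.

As in \cite{LM}, a \emph{closed geodesic} is a nonconstant horizontal loop of constant speed whose short arcs minimize length. We call it \emph{normal} if it is the projection of a periodic orbit of the sub-riemannian Hamiltonian. Every nonconstant projection of this kind is a closed geodesic.

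A free homotopy class $\alpha$ of maps $S^k\to\Lambda$ determines the \emph{min-max level}
\[
c_\alpha=\inf_{\varphi\in\alpha}\ \max_{S^k}\ J\circ\varphi .
\]
Lerario and Mondino \cite{LM} showed that some level is always positive, and that minimization gives a closed geodesic when $\pi_1(M)\neq0$. For \emph{contact} distributions they proved that every positive level is attained, and so extended the theorem of Lyusternik and Fet \cite{LF} to this case.

Their proof uses the contact hypothesis twice. It makes $\Lambda$ smooth away from the constant loops, and it provides the normal form behind the Palais--Smale condition near them. The natural question is whether every compact sub-riemannian manifold has a closed geodesic. To our knowledge, no general existence theorem for simply connected manifolds has been available beyond the contact case.

\subsection{Distributions of step two}
Write $\Delta^2=\Delta+[\Delta,\Delta]$.

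\begin{thmi}[Closed geodesics in step two]
If $\Delta^2=TM$, then every positive min-max level is the energy of a normal closed geodesic. In particular, $M$ has a closed geodesic.
\end{thmi}

There is no assumption on the rank, the corank or the abnormal curves. Thus $\Lambda$ may be singular at every energy level.

\subsection{Distributions of step three}
Let $\lambda\in T_x^*M$ be a nonzero covector that annihilates $\Delta^2_x$, and let $0\neq u\in\Delta_x$. For $v,w\in\Delta_x$ put
\[
\cL_{\lambda,u}(v,w)=\langle\lambda,[V,[U,W]](x)\rangle ,
\]
where $U,V,W$ are horizontal fields extending $u,v,w$. The value does not depend on the extensions.

We call $(\lambda,u)$ a \emph{Goh pair} if $\lambda$ annihilates $[U,[V,W]](x)$ for all horizontal $V,W$. By the Jacobi identity, this means that $\cL_{\lambda,u}$ is symmetric. It then descends to a quadratic form on $\Delta_x/\R u$, the (generalized) \emph{Legendre form} of the pair. A form is \emph{indefinite} if it takes both signs.

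\begin{thmi}[Closed geodesics in step three]
If the Legendre form of each Goh pair is either definite or indefinite, then $M$ has a smooth closed geodesic. If all these forms are indefinite, then every positive min-max level is the energy of a normal closed geodesic.
\end{thmi}

The hypothesis does not involve the metric. It holds in the following cases.
\begin{itemize}
\item \emph{Medium fat distributions} \cite{AS99}. These are exactly the distributions with no Goh pairs.
\item \emph{All distributions of rank two and step three}. Here $\Delta_x/\R u$ is a line, and if the Legendre form vanished, then $\lambda$ would annihilate all brackets of length at most three. Examples are the Cartan distributions, with growth vector $(2,3,5)$, on $S^2\times S^3$.
\end{itemize}
We also obtain a normal closed geodesic, for every metric, when $\Delta$ is generic, $d\geq3$ and $4(n-1)<3d(d-1)$. This includes generic hyperplane fields in dimension at least four.

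\subsection{A level that is not attained}
Step two is the largest step for which the min-max principle holds without further assumptions.

\begin{thmi}[Failure of the min-max principle in step three]
There are a real-analytic sub-riemannian structure of rank four and step three on the five-dimensional torus, and a class $\alpha$ of maps $S^1\to\Lambda$, such that $c_\alpha>0$ and no closed geodesic has energy $c_\alpha$.
\end{thmi}

This torus has closed geodesics of other energies. We do not settle the existence question for arbitrary bracket-generating distributions. The example shows that it cannot be settled by extending the min-max theorem of \cite{LM} to all of them.

\subsection{The method and earlier work}
We allow the endpoints of a horizontal path to differ, and we penalize their distance. The resulting functional is smooth on a smooth space, and its min-max critical points are normal geodesics of bounded Morse index. The index bound controls the components of the covector along $[\Delta,\Delta]$ by the \emph{square root} of its norm. In step two this bounds the covector. In step three the covector may diverge, and the curves could then oscillate and collapse to a point. A second use of the index bound forces them to drift at a definite rate, which prevents the collapse.

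The derivation of the Goh and Legendre conditions from finiteness of an index, by means of oscillating variations, is taken from Agrachev and Sarychev \cite{AS96,AS99}. Limits of minimizing normal extremals with diverging covectors were studied by Agrachev \cite{Ag}; see \cite{Rif,RR} for related recent work. The local minimality result that we need, Proposition \ref{prop:minimal}, is essentially known. It is due to Liu and Sussmann \cite{LS} and to Agrachev and Sarychev \cite{AS95} in rank two, and to Boarotto \cite{Boa} for strictly abnormal curves in any rank. We include a short proof. Our example confines short loops near the zero set of a sum of squares, a device that goes back to Montgomery \cite{Mon} and is also used in \cite{LS,CJM}.

For paths with \emph{fixed} endpoints, Agrachev, Boarotto and Lerario \cite{ABL} proved a minimax principle for generic structures of rank at least three, by a deformation argument. On contact three-manifolds, Colin de Verdi\`ere \cite{CdV} found infinitely many closed geodesics near each nondegenerate closed Reeb orbit.

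\subsection{Structure of the paper}
Section \ref{sec:general} contains the penalized min-max construction and the first index estimate, both valid for any distribution. It ends with the step two result, Theorem \ref{thm:two}. Section \ref{sec:three} studies diverging covectors and proves the general existence result, Theorem \ref{thm:three}, and the generic one, Corollary \ref{cor:generic}. The example is Theorem \ref{thm:example} in Section \ref{sec:example}.

\section{General theory}\label{sec:general}

\subsection{The global chart}
Let $I=[0,1]$. Fix vector fields $X_1,\dots,X_l$ spanning $\Delta$, and write $X_e=\sum e_iX_i$ for $e\in\R^l$. We choose them so that $|v|=\min\{|e|:X_e(x)=v\}$ for $v\in\Delta_x$. Let $E_x\subset\R^l$ be the orthogonal complement of the kernel of $e\mapsto X_e(x)$. It depends smoothly on $x$ and is mapped isometrically onto $\Delta_x$.

For $(u,x)\in\mathcal U=L^2(I,\R^l)\times M$, let $\gamma_{u,x}$ solve $\dot\gamma=X_{u(t)}(\gamma)$ with $\gamma(0)=x$, and put $F(u,x)=\gamma_{u,x}(1)$. The symbol $\|\cdot\|$ always denotes an $L^2$ norm. We use the following known facts.
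\begin{enumerate}
\item[(A)] The map $F$ is smooth. If $u_j\rightharpoonup u$ weakly and $x_j\to x$, then $F(u_j,x_j)\to F(u,x)$, and $\partial_uF(u_j,x_j)\to\partial_uF(u,x)$ in operator norm (\cite{BL}, \cite[Proposition 1]{LM}).
\item[(B)] Each $\gamma\in\Lambda$ has a control $u$, depending continuously on $\gamma$, with $J(\gamma)=\frac12\|u\|^2$ \cite[Proposition 4]{LM}.
\item[(C)] The inclusion of $\Lambda$ in the space $C(S^1,M)$ of all loops is a homotopy equivalence \cite[Theorem 10]{LM}.
\item[(D)] Each point has a neighborhood $W$ and a continuous map $\sigma:W\times W\to L^2(I,\R^l)$ with $F(\sigma(y,x),y)=x$ and $\sigma(x,x)=0$ (\cite{BL}, \cite[Proposition 5]{LM}, after rescaling time).
\item[(E)] There is a class $\alpha$ with $c_\alpha>0$ \cite[Corollary 13 and proof of Theorem 24]{LM}.
\end{enumerate}

Let $P_{\tau,t}$ be the flow of $X_{u(\cdot)}$ from time $\tau$ to time $t$. A \emph{lift} of $(u,x)$ is a curve of covectors along $\gamma_{u,x}$ with $\lambda(\tau)=P_{\tau,t}^*\lambda(t)$. Equivalently,
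\begin{equation}\label{eq:lift}
\frac{d}{dt}\langle\lambda,Y\rangle=\langle\lambda,[X_{u(t)},Y]\rangle\qquad\text{for every vector field }Y.
\end{equation}
A lift is \emph{abnormal} if it is nonzero and annihilates $\Delta$. It is \emph{normal} if $u_i=\langle\lambda,X_i\rangle$ for all $i$. A normal lift is an orbit of the Hamiltonian $H=\frac12\sum\langle\lambda,X_i\rangle^2$. In this case $u$ is smooth, $|u|$ is constant, and $u(t)\in E_{\gamma(t)}$.

\subsection{The penalized energy}
Embed $M$ in a Euclidean space $\R^D$. We use the induced riemannian metric to identify covectors with vectors of $\R^D$. Fix $r_0>0$ such that any two points with $|x-y|<r_0$ are joined by a unique shortest riemannian geodesic, depending continuously on them. For $\eps>0$ define
\[
\Phi_\eps(u,x)=\frac12\|u\|^2+\frac1{2\eps}|F(u,x)-x|^2 .
\]

\begin{prop}\label{prop:minmax}
Let $\alpha$ be a class of maps $S^k\to\Lambda$. For all small $\eps$, the function $\Phi_\eps$ has a critical point of Morse index at most $k$, whose value $c_\eps$ satisfies $c_\eps\leq c_\alpha$ and $\lim_{\eps\to0}c_\eps=c_\alpha$.
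\end{prop}

\begin{proof}
Let $\cO=\{|F(u,x)-x|<r_0\}\subset\mathcal U$. Closing a path with the short riemannian geodesic defines a continuous map $\mathrm{cl}:\cO\to C(S^1,M)$. Let $\Gamma$ be the set of continuous maps $\varphi:S^k\to\cO$ such that $\mathrm{cl}\circ\varphi$ represents $\alpha$, and put
\[
c_\eps=\inf_{\varphi\in\Gamma}\max\Phi_\eps\circ\varphi .
\]
By (B), $c_\eps\leq c_\alpha$. We take $\eps<1$ so small that $\{\Phi_\eps\leq c_\alpha+2\}\subset\cO$.

\emph{Convergence of the levels.}
There is a map $\sigma$ as in (D) defined on a whole neighborhood of the diagonal. To construct it, take a finite cover by sets $W_i$ as in (D) and a subordinate partition of unity $\chi_i$. Cut the short geodesic from $y$ to $x$ into consecutive arcs of relative lengths $\chi_i(x)$. Join the ends of the $i$-th arc using the $i$-th local map, or using the zero control if the arc is a point. Then concatenate these controls on time intervals of equal length.

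Let $\varphi\in\Gamma$ satisfy $\max\Phi_\eps\circ\varphi\leq c_\eps+\eps$. The endpoints of its paths are $O(\sqrt\eps)$ apart, so $\sigma$ closes them with controls of norm at most $\delta_\eps$, where $\delta_\eps\to0$. Fix $\eta\in(0,1)$, and run each path in time $1-\eta$ and its closing arc in time $\eta$. Since the closing arcs are short, for small $\eps$ the resulting map $S^k\to\Lambda$ is homotopic to $\mathrm{cl}\circ\varphi$ in $C(S^1,M)$. By (C), it belongs to $\alpha$. Hence
\[
c_\alpha\leq\frac{c_\eps+\eps}{1-\eta}+\frac{\delta_\eps^2}{2\eta}.
\]
Letting $\eps\to0$ and then $\eta\to0$ gives $c_\eps\to c_\alpha$.

\emph{The critical point.}
Fix $\eps$. Let $V_1\subset V_2\subset\cdots$ be finite-dimensional subspaces of $L^2(I,\R^l)$ with dense union, and let $\pi_j$ be the orthogonal projections onto them. Let $\Gamma_j\subset\Gamma$ consist of the maps with values in $V_j\times M$, and let $c^j$ be the min-max value of $\Phi_\eps$ over $\Gamma_j$. Since $\pi_j\to\mathrm{id}$ uniformly on compact sets, $c^j\to c_\eps$.

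On $V_j\times M$ the function $\Phi_\eps$ is proper and nonnegative. For large $j$, approximate it uniformly in $C^2$ by a Morse function. The min-max value of this Morse function over $\Gamma_j$ is attained at a critical point of index at most $k$. Otherwise, crossing that value would attach only cells of dimension greater than $k$. A nearly optimal $k$-sphere could then be pushed below the value, by a homotopy inside a sublevel set contained in $\cO$. Passing to the limit in the approximation, we obtain a critical point $(u_j,x_j)$ of $\Phi_\eps|_{V_j\times M}$ with value $c^j$ and index at most $k$.

Along a subsequence, $u_j\rightharpoonup u$ and $x_j\to x$. The equation
\[
u_j=\eps^{-1}\pi_j\,\partial_uF(u_j,x_j)^*\big(x_j-F(u_j,x_j)\big)
\]
and (A) show that $u_j\to u$ strongly. Thus $(u,x)$ is a critical point of $\Phi_\eps$ with value $c_\eps$. If its Hessian were negative definite on a space of dimension $k+1$, we could choose that space inside some $V_i\times T_xM$. In a chart, the Hessian at $(u_j,x_j)$ would be negative definite on it for large $j$, a contradiction.
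\end{proof}

\subsection{The first and second variations}
Let $(u,x)$ be a critical point given by Proposition \ref{prop:minmax}. Put $y=F(u,x)$ and $p=(x-y)/\eps\in\R^D$. Let $\lambda$ be the lift with $\lambda(1)=\langle p,\cdot\rangle|_{T_yM}$. Then
\[
d\Phi_\eps(v,\dot x)=\int_0^1\big(\langle u,v\rangle-\langle\lambda,X_v\rangle\big)\,dt+\langle p-\lambda(0),\dot x\rangle .
\]
Therefore $\lambda$ is a normal lift, and
\begin{equation}\label{eq:ends}
\lambda(0)=\langle p,\cdot\rangle|_{T_xM},\qquad\lambda(1)=\langle p,\cdot\rangle|_{T_yM}.
\end{equation}
Let $a=|u(t)|$ be the speed, and let $b=\max_t|\lambda(t)|$. We have
\begin{equation}\label{eq:level}
a^2+\eps|p|^2=2c_\eps .
\end{equation}

From here to the end of Section \ref{sec:alternative}, $C$ denotes positive constants that depend only on the fixed geometric data, on $k$ and on $c_\alpha$. The same holds for the constants in $O(\cdot)$. By \eqref{eq:level}, $a\leq C$ and $|x-y|\leq C\sqrt\eps$. Short chords of $M$ are almost tangent to $M$. Together with \eqref{eq:lift} and Gronwall's lemma, this gives for small $\eps$
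\begin{equation}\label{eq:sizes}
|\lambda(0)|\leq|p|\leq2|\lambda(0)|,\qquad|\dot\lambda|\leq Cab,\qquad|\lambda(t)|\geq b/C .
\end{equation}

Define a quadratic form on all of $L^2(I,\R^l)$ by
\[
Q(v)=\|v\|^2-\iint_{0\leq\tau\leq t\leq1}K_{\tau,t}\big(v(\tau),v(t)\big)\,d\tau\,dt,
\]
where
\[
K_{\tau,t}(e,e')=\langle\lambda(0),[P_{0,\tau}^*X_e,P_{0,t}^*X_{e'}]\rangle=\langle\lambda(\tau),[X_e,P_{\tau,t}^*X_{e'}]\rangle .
\]
If $v\in\ker\partial_uF$, the Hessian of $\Phi_\eps$ in the direction $(v,0)$ is $\|v\|^2-\langle\lambda(1),\partial_u^2F(v,v)\rangle$. This equals $Q(v)$, by the standard formula for the second differential of the endpoint map \cite[Chapter 20]{ASa}. The kernel has codimension at most $n$, so
\begin{equation}\label{eq:index}
Q\text{ is not negative definite on any space of dimension }N:=k+n+1 .
\end{equation}

For a covector $\mu$ and $e,e',e''\in\R^l$ write
\[
T_\mu(e,e',e'')=\langle\mu,[X_e,[X_{e'},X_{e''}]]\rangle ,\qquad\Omega_t(e,e')=\langle\lambda(t),[X_e,X_{e'}]\rangle .
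\]
Equation \eqref{eq:lift} gives
\begin{equation}\label{eq:ode}
\dot u=\Omega(u,\cdot),\qquad\dot\Omega=T_\lambda(u,\cdot,\cdot),\qquad\Big|\frac{d}{dt}T_\lambda\Big|\leq Cab .
\end{equation}
Applying the identity $\partial_tP_{\tau,t}^*Y=P_{\tau,t}^*[X_{u(t)},Y]$ twice, we also get, for unit vectors $e,e'$,
\begin{equation}\label{eq:kernel}
K_{\tau,t}(e,e')=\Omega_\tau(e,e')+\int_\tau^tT_{\lambda(\tau)}(e,u(t'),e')\,dt'+O\big(a^2b\,(t-\tau)^2\big).
\end{equation}

\begin{lemma}\label{lem:goh}
For all $t\in I$ we have $|\Omega_t|\leq C(1+\sqrt{ab})$.
\end{lemma}

\begin{proof}
Fix $t_0\in I$ and orthonormal vectors $e,e'$, ordered so that $\omega=\Omega_{t_0}(e,e')\geq0$. Identify their span with $\mathbb C$ by $e=1$, $e'=i$. Take an interval in $I$ of length $\theta=(1+\sqrt{ab})^{-1}$ containing $t_0$. Consider the functions that vanish outside this interval and on it have the form
\[
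v(t)=\sum_{\nu=1}^Nc_\nu\exp(2\pi i\nu t/\theta),\qquad c_\nu\in\mathbb C .
\]
Orthogonality of the exponentials gives
\[
\iint_{\tau\leq t}\Omega_{t_0}\big(v(\tau),v(t)\big)\,d\tau\,dt=\omega\sum_{\nu=1}^N\frac{\theta^2|c_\nu|^2}{2\pi\nu}\geq\frac{\omega\theta}{2\pi N}\|v\|^2 .
\]
By \eqref{eq:ode} and \eqref{eq:kernel}, $K_{\tau,t}=\Omega_{t_0}+O(ab\theta)$ on the interval. Since $(\int|v|)^2\leq\theta\|v\|^2$, we obtain
\[
Q(v)\leq\Big(1-\frac{\omega\theta}{2\pi N}+Cab\theta^2\Big)\|v\|^2 .
\]
By \eqref{eq:index}, the factor in parentheses is nonnegative. As $ab\theta^2\leq1$, it follows that $\omega\leq C/\theta$.
\end{proof}

\subsection{Closed geodesics in step two}
Fix $\alpha$ with $c_\alpha>0$ and a sequence $\eps_j\to0$. We attach the index $j$ to the objects associated with the critical point of $\Phi_{\eps_j}$, and we write $\gamma_j=\gamma_{u_j,x_j}$.

\begin{lemma}\label{lem:bounded}
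If $(b_j)$ has a bounded subsequence, then there is a normal closed geodesic of energy $c_\alpha$.
\end{lemma}

\begin{proof}
By \eqref{eq:sizes} we may assume that $p_j\to p$ and $x_j\to x$. Then $y_j\to x$ as well. By \eqref{eq:ends}, both $\lambda_j(0)$ and $\lambda_j(1)$ converge to $\langle p,\cdot\rangle|_{T_xM}$. This covector is therefore fixed by the time-one map of $H$. By \eqref{eq:level}, the value of $H$ on it is $\lim a_j^2/2=c_\alpha>0$.
\end{proof}

\begin{thm}\label{thm:two}
If $\Delta^2=TM$, then every level $c_\alpha>0$ is the energy of a normal closed geodesic. In particular, $M$ has a closed geodesic.
\end{thm}

\begin{proof}
The fields $X_i$ and their pairwise brackets span $TM$, and $M$ is compact. Hence $|\lambda(t)|\leq C(|u(t)|+|\Omega_t|)$. Lemma \ref{lem:goh} gives $b_j\leq C(1+\sqrt{b_j})$, so $(b_j)$ is bounded. We conclude by Lemma \ref{lem:bounded} and (E).
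\end{proof}

\section{Sub-riemannian manifolds of step three}\label{sec:three}

\subsection{Diverging covectors}
We keep the sequence of the previous section. In this subsection we assume that $b_j\to\infty$, and we make no assumption on the step. The penalty could carry almost all of the energy, so we first bound the speed from below.

\begin{lemma}\label{lem:speed}
We have $a_jb_j\to\infty$ and $|x_j-y_j|/a_j\to0$.
\end{lemma}

\begin{proof}
We drop the index $j$, and we may assume $b\geq1$. By \eqref{eq:ends}, \eqref{eq:sizes} and the identity $\langle\lambda(t),\dot\gamma(t)\rangle=a^2$,
\[
\eps|\lambda(0)|^2=|\langle\lambda(0),y-x\rangle|=\Big|\int_0^1\langle\lambda(0),\dot\gamma(t)\rangle\,dt\Big|\leq a^2+Ca^2b .
\]
So \eqref{eq:level} gives $c_\eps\leq Ca^2b$. Since $c_\eps\to c_\alpha>0$, we get $a\geq1/(C\sqrt b)$. Also $|x-y|=\eps|p|\leq2c_\alpha/|p|\leq C/b$. Both claims follow.
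\end{proof}

Put
\[
\theta_j=(a_jb_j)^{-1/2}\to0,\qquad\mu_j=\lambda_j/b_j,\qquad\xi_j=u_j/a_j .
\]
Thus $\xi_j(t)$ is a unit vector of $E_{\gamma_j(t)}$, and Lemma \ref{lem:goh} reads
\begin{equation}\label{eq:B}
\theta_j|\Omega_j|\leq C .
\end{equation}
The next lemma is the main estimate of this section. For $s=0$ it yields the generalized Legendre condition in the limit. The additional term is quadratic in $\xi_j$, so it does not disappear when $\xi_j$ oscillates.

\begin{lemma}[Drift inequality]\label{lem:drift}
For every interval $I'\subset I$, every unit vector $e\in\R^l$ and every $s\in[0,1]$,
\[
\liminf_{j\to\infty}\int_{I'}\Big(T_{\mu_j}(e,\xi_j,e)-2s\,|T_{\mu_j}(e,\xi_j,\cdot)|^2\Big)\,dt\geq-Cs^2|I'| .
\]
\end{lemma}

\begin{proof}
We drop the index $j$ and denote the integrand by $g$, so that $|g|\leq C$. Fix $R>2$. Constants that depend on $R$ carry the subscript $R$. Cut $I'$ into \emph{blocks} of length $R\theta$ and a shorter remainder.

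\emph{A variation on one block.}
On a block $[t_0,t_0+R\theta]$ we use the variable $r=(t-t_0)/\theta\in[0,R]$, and a prime denotes $d/dr$. Put $B=\theta\Omega$ and $T=T_{\mu(t_0)}$. Since $ab\theta^2=1$, equations \eqref{eq:ode} and \eqref{eq:B} give
\[
|B|\leq C,\qquad\xi'=B(\xi,\cdot),\qquad B'=T_\mu(\xi,\cdot,\cdot),\qquad T_\mu=T+O_R(\theta).
\]
Let $\phi(r)\in\R^l$ be the vector representing the linear form $T(e,\xi(r),\cdot)$, and set
\[
\chi(r)=\min\{1,r,R-r\},\qquad w=\chi\cdot(e-s\phi).
\]
The functions $\phi,\phi',w,w'$ are bounded by $C$. Let $v$ equal $w'$ on the block and zero elsewhere. We insert \eqref{eq:kernel} in $Q(v)$. Since $w(0)=w(R)=0$,
\begin{align*}
\iint_{r_1\leq r_2}B_{r_1}\big(w'(r_1),w'(r_2)\big)&=-\int_0^RB(w',w)\,dr,\\
\iiint_{r_1\leq r\leq r_2}T\big(w'(r_1),\xi(r),w'(r_2)\big)&=-\int_0^RT(w,\xi,w)\,dr .
\end{align*}
Therefore
\[
\theta^{-1}Q(v)=\int_0^R\Big(|w'|^2+B(w',w)+T(w,\xi,w)\Big)\,dr+O_R(\theta).
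\]

Replacing $\chi$ by $1$ changes this integral by at most $C$. We then expand it in $s$. The constant term is $\int T(e,\xi,e)$, and the quadratic term is at most $Cs^2R$. The linear term is
\[
-s\int_0^R\Big(B(\phi',e)+T(\phi,\xi,e)+T(e,\xi,\phi)\Big)\,dr .
\]
Integration by parts gives $\int B(\phi',e)=-\int T(\xi,\phi,e)+O(1)+O_R(\theta)$. The Jacobi identity gives
\[
T(\phi,\xi,e)-T(\xi,\phi,e)=T(e,\xi,\phi)=|\phi|^2 .
\]
So the linear term is $-2s\int|\phi|^2+O(1)+O_R(\theta)$. Altogether,
\begin{equation}\label{eq:block}
\theta^{-1}Q(v)\leq\int_0^Rg\,dr+Cs^2R+C+C_R\theta .
\end{equation}

\emph{Different blocks.}
Another integration by parts shows that the vector field
\[
Z_v=\int P_{0,t}^*X_{v(t)}\,dt=-\theta\int P_{0,t}^*[X_u,X_w]\,dt
\]
has $C^1$ norm at most $C_Ra\theta^2$. For variations $v_1,v_2$ on two different blocks, it follows that
\[
|Q(v_1,v_2)|=\tfrac12|\langle\lambda(0),[Z_{v_1},Z_{v_2}]\rangle|\leq C_Rba^2\theta^4\leq C_R\theta^2 .
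\]
If $N$ blocks had $Q(v)\leq-\theta$, then for small $\theta$ the form $Q$ would be negative definite on the span of their variations. This contradicts \eqref{eq:index}.

Hence, for large $j$, we have $Q(v)>-\theta$ on all blocks with fewer than $N$ exceptions. Summing \eqref{eq:block} over the other blocks, and using $|g|\leq C$ on the rest of $I'$, we find
\[
\int_{I'}g\,dt\geq-\big(Cs^2+C/R+C_R\theta\big)|I'|-CNR\theta .
\]
Now let $j\to\infty$, and then $R\to\infty$.
\end{proof}

\subsection{The limit loop}\label{sec:alternative}

\begin{thm}\label{thm:alternative}
Assume that no Goh pair has zero Legendre form, and let $c_\alpha>0$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is a normal closed geodesic of energy $c_\alpha$.
\item[(b)] There is a Lipschitz horizontal loop $\gamma$ with $J(\gamma)\leq c_\alpha$ and with speed bounded away from zero. It has a periodic abnormal lift $\mu$ annihilating $\Delta^2$, and for almost every $t$ the pair $(\mu(t),\dot\gamma(t))$ is a Goh pair with nonnegative Legendre form.
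\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem:bounded} we may assume that $b_j\to\infty$. The curves $\mu_j$ are uniformly Lipschitz. Along a subsequence, $a_j\to a\geq0$, $\xi_j\rightharpoonup\xi$ weakly in $L^2$, and $\gamma_j\to\gamma$ and $\mu_j\to\mu$ uniformly. Then $|\xi|\leq1$ and $\xi(t)\in E_{\gamma(t)}$ almost everywhere. The curve $\gamma$ has control $a\xi$, and $\mu$ is a lift of it.

By \eqref{eq:ends} and \eqref{eq:sizes}, $\gamma$ is closed, $\mu(0)=\mu(1)$ and $|\mu|\geq1/C$. Since $u_j/b_j\to0$ and, by Lemma \ref{lem:goh}, $\Omega_j/b_j\to0$, the lift $\mu$ annihilates $\Delta^2$. By \eqref{eq:ode}, the derivative of $\theta_j^2\Omega_j$ is $T_{\mu_j}(\xi_j,\cdot,\cdot)$. By \eqref{eq:B}, $\theta_j^2\Omega_j\to0$ uniformly. Together with Lemma \ref{lem:drift} for $s=0$, this shows that for almost every $t$
\begin{equation}\label{eq:gohleg}
T_\mu(\xi,\cdot,\cdot)=0\qquad\text{and}\qquad T_\mu(e,\xi,e)\geq0\quad\text{for all }e\in\R^l .
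\end{equation}

It remains to show that $a>0$ and that $\xi$ is bounded away from zero. Let $\mathbf e_1,\dots,\mathbf e_l$ be the standard basis of $\R^l$. There is $\delta>0$ such that
\[
\sum_i|T_{\mu_j(t)}(\mathbf e_i,\xi_j(t),\cdot)|^2\geq\delta\qquad\text{for all }t\text{ and all large }j .
\]
Otherwise, a limit would give a nonzero covector $\lambda$ annihilating $\Delta^2$ and a horizontal unit vector $u$ with $\cL_{\lambda,u}=0$. The zero form is symmetric, so this would be a Goh pair with zero Legendre form.

Choose $s\in(0,1]$ with $\delta'=2s\delta-lCs^2>0$, where $C$ is the constant of Lemma \ref{lem:drift}. Summing that lemma over the basis, for every interval $I'$, we get
\begin{equation}\label{eq:trace}
\sum_iT_{\mu(t)}(\mathbf e_i,\xi(t),\mathbf e_i)\geq\delta'\qquad\text{for almost every }t .
\end{equation}
In particular, $|\xi|$ is bounded away from zero.

Suppose that $a=0$. Then $\gamma\equiv x$ and $\mu$ are constant. Integrating \eqref{eq:trace} shows that $\bar\xi=\int_0^1\xi\,dt\in E_x$ is nonzero. Hence
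\[
\frac{y_j-x_j}{a_j}=\int_0^1X_{\xi_j}(\gamma_j)\,dt\longrightarrow X_{\bar\xi}(x)\neq0,
\]
contradicting Lemma \ref{lem:speed}. So $a>0$. Since $J(\gamma)\leq a^2/2\leq c_\alpha$, (b) holds.
\end{proof}

\subsection{Local minimality}
We include the proof of the next statement for completeness; compare \cite{LS,AS95,Boa}.

\begin{prop}\label{prop:minimal}
Assume that the Legendre form of each Goh pair is definite or indefinite. Then a loop as in Theorem \ref{thm:alternative}(b), reparametrized with constant speed, is a smooth closed geodesic.
\end{prop}

\begin{proof}
Parametrize $\gamma$ by arclength. Its control $\xi(t)\in E_{\gamma(t)}$ is then a unit vector, and \eqref{eq:gohleg} holds almost everywhere. It is enough to work near $t=0$. In this proof the constants depend on $\gamma$ and $\mu$.

\emph{Smoothness.}
Choose times $t_i\to0$ at which \eqref{eq:gohleg} holds and $\xi(t_i)\to\xi_0$. Then $(\mu(0),X_{\xi_0})$ is a Goh pair. Its Legendre form is nonnegative, hence positive definite. Complete $\xi_0$ to an orthonormal basis $\xi_0,f_2,\dots,f_d$ of $E_{\gamma(0)}$. For a covector $\mu'\in T_{x'}^*M$ near $\mu(0)$, the linear map
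\[
E_{x'}\to\R^{d-1},\qquad e\mapsto\big(T_{\mu'}(e,\xi_0,f_i)\big)_{i=2}^d
\]
is onto, because it is onto for $\mu'=\mu(0)$. Its kernel is spanned by a unit vector $\nu(\mu')$ that depends smoothly on $\mu'$, with $\nu(\mu(0))=\xi_0$.

The first condition in \eqref{eq:gohleg} gives $\xi=\pm\nu(\mu)$ almost everywhere near $0$. The second, with $e=f_2$, selects the plus sign. So $\mu$ solves a smooth autonomous differential equation, and $\mu$ and $\gamma$ are smooth.

\emph{An adapted one-form.}
Choose coordinates $(t,q,z)\in\R\times\R^{d-1}\times\R^{n-d}$ in which $\gamma(t)=(t,0,0)$ and the vectors $\partial_t,\partial_{q_i}$ form an orthonormal basis of $\Delta$ along $\gamma$. Write $\zeta=(q,z)$. Then $\Delta$ is the common kernel of forms $\omega_i=dz_i+O(|\zeta|)$, and a horizontal vector has norm $(1+O(|\zeta|))(\dot t^2+|\dot q|^2)^{1/2}$.

Let $\omega$ be a one-form that annihilates $\Delta$ and equals $\mu$ along $\gamma$. At the points of $\gamma$ we have $d\omega(\partial_t,\cdot)=0$ by \eqref{eq:lift}, and $d\omega(\partial_{q_i},\partial_{q_j})=0$ because $\mu$ annihilates $\Delta^2$. Hence $d\omega=\sum c_{ij}(t)\,d\zeta_i\wedge dz_j$ along $\gamma$. After subtracting $\sum c_{ij}(t)\zeta_i\omega_j$ from $\omega$, we may assume that $d\omega$ vanishes along $\gamma$.

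For horizontal fields $U,V$, we then have $\omega([V,[U,V]])=V\big(d\omega(V,U)\big)$ along $\gamma$. The radial homotopy formula in $\zeta$ now gives $\omega=d\psi+\beta$, where $\psi=0$ on $\gamma$, $\beta=O(|\zeta|^2)$, and
\begin{equation}\label{eq:beta}
\beta(\partial_t)=\int_0^1d\omega_{(t,r\zeta)}(\zeta,\partial_t)\,dr=\tfrac12\cL_{\mu(t),\dot\gamma(t)}(q,q)+O\big(|\zeta||z|+|\zeta|^3\big).
\end{equation}

\emph{Comparison.}
Let $\ell>0$ be small, and let $\eta$ be a horizontal curve from $\gamma(-\ell)$ to $\gamma(\ell)$ of length at most $2\ell$. It stays in the chart. Parametrize it on $[0,S]$ so that $\dot t^2+|\dot q|^2=1$, and put
\[
\cE=S-2\ell=\int_0^S(1-\dot t)\geq0,\qquad h=\max|q| .
\]
Then $S\leq C\ell$, $h\leq C\ell$ and $\|\dot q\|^2\leq2\cE$. Since $|\dot z|\leq C|\zeta|$, Gronwall's lemma gives $\max|z|\leq C\int|q|$. It follows that $\|z\|\leq C\ell\|q\|$ and $|\zeta|\leq Ch$.

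We have $\int_\eta\beta=\int_\eta\omega=0$. Write $\dot t=1-(1-\dot t)$ in this integral, and use \eqref{eq:beta} and the positivity of the Legendre form. This gives
\[
\|q\|^2\leq C\big(\ell\|q\|^2+h^2\cE+h\|q\|\sqrt\cE\big),
\]
where the last term bounds $\int|\zeta|^2|\dot q|$. For small $\ell$ we conclude that $\|q\|\leq Ch\sqrt\cE$. Then $h^2\leq2\|q\|\|\dot q\|\leq Ch\cE$, so $h\leq C\cE$. Finally, for small $\ell$,
\[
\mathrm{Length}(\eta)\geq S-C\ell h\geq2\ell+(1-C\ell)\cE\geq2\ell .\qedhere
\]
\end{proof}

\subsection{The existence of a closed geodesic}

\begin{thm}\label{thm:three}
Assume that the Legendre form of each Goh pair is definite or indefinite. Then for every level $c_\alpha>0$ there is a smooth closed geodesic of energy at most $c_\alpha$. In particular, $M$ has a closed geodesic. If all these forms are indefinite, there is a normal closed geodesic of energy exactly $c_\alpha$.
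\end{thm}

\begin{proof}
Since $d\geq2$, no Legendre form is zero, and Theorem \ref{thm:alternative} applies. In case (b) we use Proposition \ref{prop:minimal}, noting that passing to constant speed does not increase the energy. If all the forms are indefinite, case (b) cannot occur. A positive level exists by (E).
\end{proof}

\begin{cor}\label{cor:generic}
Let $d\geq3$ and $4(n-1)<3d(d-1)$. There is a $C^\infty$ open and dense set of distributions of rank $d$ on $M$ for which, whatever the metric, every level $c_\alpha>0$ is the energy of a normal closed geodesic.
\end{cor}

\begin{proof}
Chitour, Jean and Tr\'elat \cite[Corollary 2.5]{CJT} proved that, for an open dense set of distributions of rank $d\geq3$, no nonconstant curve has an abnormal lift annihilating $\Delta^2$. This excludes case (b) of Theorem \ref{thm:alternative}. It remains to show that the hypothesis of that theorem is generic. Note that this hypothesis implies that $\Delta$ is bracket-generating.

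Let $Y_1,\dots,Y_d$ be a local frame, and fix $\lambda\neq0$. The pair $(\lambda,Y_1)$ is a Goh pair with zero Legendre form exactly when
\[
\langle\lambda,Y_j\rangle=0,\qquad\langle\lambda,[Y_i,Y_j]\rangle=0\ \ (i<j),\qquad\langle\lambda,[Y_i,[Y_1,Y_j]]\rangle=0\ \ (j\geq2).
\]
These are $d+\frac32d(d-1)$ polynomial equations on the $2$-jet of the frame, and they are independent at each solution. Indeed, take centered coordinates with $Y_i=\partial_{x_i}$ and $\lambda=dz$ at the origin. Adding to $Y_j$ multiples of $\partial_z$, $x_i\partial_z$ and $x_1x_i\partial_z$ varies the three groups of equations by an invertible triangular matrix.

Now let $\lambda$ and the distinguished horizontal direction vary projectively. The bad $2$-jets form a closed semialgebraic set, invariant under changes of frame, of codimension at least
\[
d+\tfrac32d(d-1)-(n-1)-(d-1)>n .
\]
By Thom's transversality theorem, an open dense set of distributions avoids it.
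\end{proof}

\section{A min-max level without closed geodesics}\label{sec:example}

Let $\ell=1/100$ and $M=(\R/\ell\Z)\times(\R/2\pi\Z)^4$, with coordinates $(x,s,w,y,z)$. For a parameter $\kappa\in(0,1/12)$ put
\begin{gather*}
A=\sin^2s\,\sin^2w+\sin^2y,\qquad G=\sin^4s+\sin^2w+\sin^2y,\\
f=1+\tfrac14\sin w-\kappa G>\tfrac12 .
\end{gather*}
Consider the distribution $\Delta=\ker(dz-A\,dx)$ with the metric $f^2dx^2+ds^2+dw^2+dy^2$. We have $\Delta^2\neq TM$ exactly on $\Sigma=\{dA=0\}$. Since $\partial_yA$ and $\partial_y^2A$ never vanish together, the step is three.

The loops $\gamma_s(t)=(\ell t,s,0,0,0)$ are horizontal and have length $\ell(1-\kappa\sin^4s)$. Let $\alpha$ be the class of the map $s\mapsto\gamma_s$, $s\in\R/2\pi\Z$. Along the longest loops $\gamma_0$ and $\gamma_\pi$, the Legendre form is a multiple of $dy^2$, so it is semidefinite and degenerate.

\subsection{The level}

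\begin{lemma}\label{lem:level}
For every $\kappa\in(0,1/12)$ we have $c_\alpha=\ell^2/2$.
\end{lemma}

\begin{proof}
The loops $\gamma_s$ show that $c_\alpha\leq\ell^2/2$. Let $\mathcal Z\subset\Lambda$ be the set of loops that are freely homotopic to $\gamma_0$ and have length $L<\ell$. Parametrize such a loop on $[0,S]$ by the Euclidean arclength of $(x,s,w,y)$, and put
\[
\cE=S-\ell=\int(1-\dot x)\geq0,\qquad m=\min|\sin s| .
\]
The functions $L$, $\cE$ and $m$ are continuous on $\mathcal Z$. From $L\geq\int\min\{f,1\}$ we get $S\leq2\ell$, hence $\cE\leq S/2\leq\ell$, and also
\begin{equation}\label{eq:gain}
\ell-L+\cE=S-L\leq\int\big(|\sin w|+\sin^2y+\sin^4s\big).
\end{equation}
Moreover $\int(\dot s^2+\dot w^2+\dot y^2)=\int(1-\dot x^2)\leq2\cE$.

The function $Y=\sqrt A$ is $1$-Lipschitz in $(s,w,y)$, so $\|\dot Y\|^2\leq2\cE$. Let $h$ be its maximum along the loop. The loop does not wind in the $z$ direction, so $\int A\dot x=0$. Hence $\|Y\|^2=\int A(1-\dot x)\leq h^2\cE$. Since $Y$ is periodic,
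\[
h^2\leq\frac{\|Y\|^2}{S}+\int|Y\dot Y|\leq\frac{h^2}2+\sqrt2\,h\cE .
\]
Thus $h\leq2\sqrt2\,\cE$ and $\int A\leq8\cE^3$.

Let $\mathcal V\subset\mathcal Z$ be the open subset where $\cE<m^2$. On $\mathcal V$ we have
\begin{gather*}
\int|\sin w|\leq\frac{\sqrt S\,\|Y\|}{m}\leq4\sqrt\ell\,m^2,\qquad\int\sin^2y\leq8\ell^2m^2,\\
\max|\sin s|\leq m+\tfrac12\int|\dot s|\leq m+\sqrt{\ell\cE}\leq\tfrac{11}{10}m,\qquad\int\sin^4s\leq3\ell m^2 .
\end{gather*}
As $\ell=1/100$, inequality \eqref{eq:gain} gives $\ell-L+\cE\leq m^2/2$ on $\mathcal V$. Conversely, a loop of $\mathcal Z$ satisfying this last inequality lies in $\mathcal V$, because $L<\ell$. So $\mathcal V$ is also closed in $\mathcal Z$.

If $c_\alpha<\ell^2/2$, then some representative of $\alpha$ takes its values in $\mathcal Z$. Its base points wind once in the $s$ direction. One of its loops therefore meets $\{s=\pi/2\}$. That loop has $m\geq1-\ell$, so it lies in $\mathcal V$. Another loop meets $\{s=0\}$, so it has $m=0$ and is not in $\mathcal V$. This contradicts the connectedness of $S^1$.
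\end{proof}

\subsection{The closed geodesics}

\begin{thm}\label{thm:example}
For almost every $\kappa\in(0,1/12)$, no closed geodesic has energy $c_\alpha$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:level}, we must exclude closed geodesics of length $\ell$.

\emph{Periodic orbits.}
Call a \emph{sheet} any submanifold of the $(x,s,w,y)$-torus obtained by fixing some of $s,w,y$ at values in $\frac\pi2\Z$. There are finitely many sheets, and each inherits a riemannian metric. Let $H_\kappa$ be either the geodesic Hamiltonian of a sheet or the sub-riemannian Hamiltonian
\[
\tfrac12\big(f^{-2}(p_x+Ap_z)^2+p_s^2+p_w^2+p_y^2\big).
\]
In every case, $\partial_\kappa H_\kappa=fG\dot x^2$ along orbits.

Consider the pairs $(\lambda,\kappa)$ such that $H_\kappa(\lambda)=\ell^2/2$ and $\lambda$ is fixed by the time-one map of $H_\kappa$. They form a real-analytic set, which is a countable union of smooth submanifolds. On this set the action $\int_0^1(\langle\lambda,\dot\gamma\rangle-H_\kappa)\,dt$ is constantly $\ell^2/2$. By Hamilton's equations, its differential along each submanifold is $-\big(\int_0^1\partial_\kappa H_\kappa\,dt\big)\,d\kappa$.

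By Sard's theorem, almost every $\kappa$ is a regular value of the projection $(\lambda,\kappa)\mapsto\kappa$ on all these submanifolds, for all our Hamiltonians. Fix such a $\kappa$. Then every periodic orbit of length $\ell$ has $G\dot x^2\equiv0$. By analyticity, $\dot x\equiv0$ or $G\equiv0$.

If $\dot x\equiv0$, then $(s,w,y)$ is a closed straight line, of length at least $2\pi$. So $G\equiv0$, and $s,w,y$ are constants in $\pi\Z$. If $w$ is one of the free variables of $H_\kappa$, this is impossible too, because at such points $dA=0$ and $\ddot w=f\,\partial_wf\,\dot x^2\neq0$. We conclude:
\begin{itemize}
\item[($*$)] there is no normal closed geodesic of length $\ell$, and a closed geodesic of length $\ell$ in a sheet can occur only if $w$ is fixed on the sheet and $G\equiv0$ on the geodesic.
\end{itemize}
Now suppose that $\gamma$ is any closed sub-riemannian geodesic of length $\ell$.

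\emph{The case $\gamma\not\subset\Sigma$.}
A minimizer with no normal lift has an abnormal lift annihilating $\Delta^2$ (\cite{AS99}, \cite[Chapter 12]{ABB}), so it lies in $\Sigma$. A minimizing arc not contained in $\Sigma$ is therefore normal. It is then analytic, and meets $\Sigma$ at finitely many times. It follows that the closure of $\{t:\gamma(t)\notin\Sigma\}$ is open, so it is the whole circle. Hence $\gamma$ is analytic and all its short arcs have normal lifts.

If these lifts are unique, they glue to a periodic orbit, contradicting ($*$). Otherwise, the difference of two of them is an abnormal lift $\mu$ of some arc. Differentiating $\langle\mu,\partial_s\rangle=\langle\mu,\partial_w\rangle=\langle\mu,\partial_y\rangle=0$ gives $\dot x\,dA=0$ on that arc. By analyticity $\dot x\equiv0$, and again the length is at least $2\pi$.

\emph{The case $\gamma\subset\Sigma$.}
We have
\[
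\Sigma=\{\sin2y=0\}\cap\big(\{\sin s=0\}\cup\{\sin w=0\}\cup\{\cos s=\cos w=0\}\big).
\]
Thus $\Sigma$ lies over a finite union of sheets, on each of which $A$ is constant. Over such a sheet, the $z$-displacement of a horizontal curve is determined by its $x$-displacement. So any arc of $\gamma$ over one of these sheets projects to a riemannian geodesic of that sheet.

If $\sin s\equiv0$ on $\gamma$, we obtain a closed geodesic of a sheet on which $w$ is free. If $\sin s$ never vanishes, then $w$ is constant, and we obtain a closed geodesic of a sheet along which $G>0$. Both contradict ($*$).

In the remaining case there is an arc, of duration at most $1$, on which $\sin s$ vanishes exactly at the endpoints. On this arc $w$ is a constant in $\pi\Z$. Since $\ell<\pi$ and the structure is $\pi$-periodic in $s$, we may assume that $s=0$ at both ends. The geodesic equation of the sheet and the bound $|f\dot x|\leq\ell$ give
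\[
|\ddot s|=|f\,\partial_sf|\,\dot x^2\leq8\kappa\ell^2|s|\leq\ell^2|s| .
\]
By the Poincar\'e inequality, $\int\dot s^2\leq\ell^2\int s^2\leq(\ell/\pi)^2\int\dot s^2$. So $s\equiv0$ on the arc, a contradiction.
\end{proof}

\end{document}
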